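\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\HV}{H^1_{V,\mathrm{r}}}

\begin{document}

\title{Uniqueness of radial bound states with a prescribed number of nodes\\ for nonlinear Schr\"odinger equations with potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equation $-\Delta u+V(|x|)u=K(|x|)|u|^{q-2}u$, $N\geq3$, has up to sign at most one radial bound state with any given number of nodes, for a large class of unbounded or decaying potentials. For $K=1$ the class contains every sum of powers $V=\sum A_i|x|^{a_i}$, $A_i>0$, with the sole exception of the dilation invariant equation. In the existence range of Su, Wang and Willem this gives a complete list of the radial solutions, all of which are nondegenerate. Uniqueness of excited states was conjectured by Berestycki and Lions, and was recently proved by Tang for $V=K=1$. Our proof is different and rests on a convexity that appears when the phase of the solution is used as the independent variable. We also prove the conjecture for a family of double power nonlinearities which includes the cubic--quintic equation in $\R^3$.
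\bigskip

\noindent\textbf{MSC (2020):} Primary 35J61; Secondary 35A02, 35Q55, 34B40\smallskip

\noindent\textbf{Keywords:} Nonlinear Schr\"odinger equation, unbounded or decaying potentials, nodal solutions, uniqueness, nondegeneracy
\end{abstract}

\section{Introduction and main results}

This paper classifies the radial solutions of
\begin{equation}\label{eq}
-\Delta u+V(|x|)u=K(|x|)f(u)\quad\text{in }\Omega\subseteq\R^N,\ N\geq3 .
\end{equation}
Here $\Omega$ is $\R^N$, a ball, an annulus or the exterior of a ball, with radii $0\leq r_-<r_+\leq\infty$ and Dirichlet conditions on $\partial\Omega$. Except in Section \ref{sec:double}, the nonlinearity is $f(u)=|u|^{q-2}u$ with $q>2$.

A positive function $\psi$ on $(0,\infty)$ is \emph{geometrically convex} if $t\mapsto\log\psi(e^t)$ is convex. All the powers $r^a$ have this property, and it is preserved by sums and products. Our assumptions are:
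\begin{itemize}
\item[$(\mathbf K)$] $K:(0,\infty)\to(0,\infty)$ is smooth, and $rK'(r)/K(r)$ is bounded and nonincreasing;
\item[$(\mathbf V)$] $V:(0,\infty)\to[0,\infty)$ is smooth, and the function
\[
W:=r^{2N-2}\varphi^3\,(-\Delta\varphi+V\varphi),\qquad\text{where }\varphi:=\big(r^{2N-2}K\big)^{-\frac1{q+2}},
\]
is geometrically convex.
\end{itemize}
If $K=r^b$, then $\varphi=r^{-\kappa}$ with $\kappa=\frac{2N-2+b}{q+2}$, and
\begin{equation}\label{Wpower}
W=r^{2N-2-4\kappa}\big(V+\kappa(N-2-\kappa)r^{-2}\big).
\end{equation}
So the assumptions hold for every smooth geometrically convex $V$ as soon as $0\leq\kappa\leq N-2$, that is,
\begin{equation}\label{brange}
-(2N-2)\leq b\leq (N-2)q-2 .
\end{equation}
In particular they hold for $K=1$ and every $q>2$.

Let $\HV$ be the Hilbert space of the radial functions $u\in D^{1,2}_0(\Omega)$ with
$\|u\|^2:=\int_\Omega(|\nabla u|^2+Vu^2)\,dx<\infty$, and let $L^q_K:=L^q(\Omega,K\,dx)$. A \emph{bound state} is a nonzero $u\in\HV\cap L^q_K$ which solves (\ref{eq}) for $r_-<|x|<r_+$. If $\HV\hookrightarrow L^q_K$, these are exactly the nontrivial weak radial solutions. The \emph{nodes} of $u$ are its zeros in $(r_-,r_+)$, which are simple. Morse index and nondegeneracy always refer to the quadratic form
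\[
Q_u(\eta):=\int_\Omega\big(|\nabla\eta|^2+V\eta^2-Kf'(u)\eta^2\big)\,dx
\]
on the radial space $\HV$. We write $2^*:=2N/(N-2)$.

Bound states are the profiles of standing waves of nonlinear Schr\"odinger and Klein--Gordon equations. For unbounded or decaying potentials their existence has been widely studied; see Guida and Rolando \cite{GR} and the references there. For pure powers the theory rests on the following result. Set $q(a,b):=2\frac{2N-2+2b-a}{2N-2+a}$ if $a>-(2N-2)$, and $q(a,b):=\infty$ otherwise.

\begin{theorem}[{\cite{SWW}; see also \cite{GR}}]\label{thm:SWW}
Let $\Omega=\R^N$. Assume $V\geq cr^{a_0}$, $K\leq Cr^{b_0}$ near zero and $V\geq cr^a$, $K\leq Cr^b$ near infinity, with $c,C>0$ and $b_0>\min\{a_0,-2\}$. Then $\HV$ is compactly embedded into $L^q_K$ provided that
\begin{equation}\label{range}
\max\big\{2,\,q(\max\{a,-2\},b)\big\}<q<q(\min\{a_0,-2\},b_0).
\end{equation}
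\end{theorem}

Compactness yields a radial ground state and infinitely many other radial solutions, but it does not say what the solution set is. For positive solutions this is the classical uniqueness problem, solved by Kwong \cite{Kwong} for $V=K=1$ and then for wide classes of potentials in \cite{KT,BO,SW}, among others.

Much less is known for sign-changing solutions. Berestycki and Lions \cite{BL} conjectured that, at least for suitable nonlinearities, the autonomous equation has exactly one radial solution with $k$ nodes, up to sign. This was proved under strong restrictions on the nonlinearity in \cite{CGY}, for almost critical powers in \cite{AWY}, and by computer for the first twenty excited states of the cubic equation in $\R^3$ in \cite{CLS}. The equation with $V=0$ is treated in \cite{Yan}. The pure power case was finally settled by Tang.

\begin{theorem}[{\cite{Tang}}]\label{thm:Tang}
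Let $\Omega=\R^N$, $V=K=1$ and $2<q<2^*$. For every $k\geq1$, Eq. (\ref{eq}) has exactly one bound state with $k$ nodes, up to sign.
\end{theorem}

The proof in \cite{Tang} is a shooting argument, with auxiliary functions designed for the autonomous equation. We are not aware of a corresponding result for the harmonic oscillator or for the decaying potentials of Theorem \ref{thm:SWW}.

One case must be left out. We say that (\ref{eq}) is \emph{dilation invariant} if $\Omega=\R^N$, $V=Ar^{-2}$ and $K=cr^{(N-2)q/2-N}$ for some constants $A,c$. Bound states then come in continuous families. Our main results are the following.

\begin{theorem}\label{thm:unique}
Assume $(\mathbf K)$, $(\mathbf V)$, and that (\ref{eq}) is not dilation invariant. Then, for every $k\geq0$, Eq. (\ref{eq}) has at most one bound state with exactly $k$ nodes, up to sign.
\end{theorem}

\begin{theorem}\label{thm:class}
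Under the same assumptions, suppose that $\HV\hookrightarrow L^q_K$. Then every bound state has a finite number $k$ of nodes, is nondegenerate and has Morse index $k+1$. If the embedding is compact, the set of all bound states is
\[
\{\pm u_0,\ \pm u_1,\ \pm u_2,\ \dots\},\qquad\text{where $u_k$ has exactly $k$ nodes.}
\]
\end{theorem}

These theorems contain Theorem \ref{thm:Tang}. The next corollary shows that both potentials may have different rates at zero and at infinity.

\begin{corollary}\label{cor}
Let $\Omega=\R^N$ and
\[
V=\sum_i A_ir^{a_i},\qquad K=\Big(\sum_j B_j\,r^{-b_j/(q+2)}\Big)^{-(q+2)}\asymp\min_j r^{b_j},
\]
where the sums are finite, $A_i,B_j>0$, $a_i\in\R$, and each $b_j$ satisfies (\ref{brange}). If these potentials and $q$ satisfy the hypotheses of Theorem \ref{thm:SWW}, then all the conclusions of Theorem \ref{thm:class} hold.
\end{corollary}

Indeed $\varphi=\sum B_jr^{-\kappa_j}$ with $0\leq\kappa_j\leq N-2$, so that $W$ is a sum of powers with positive coefficients.

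In Section \ref{sec:double} we obtain the same classification for $-\Delta u+\omega u=|u|^{q-2}u-|u|^{p-2}u$ in $\R^N$, for all $2<q\leq2^*$, all $p>q$ and all frequencies $\omega>0$ for which solutions exist (Theorem \ref{thm:double}).

Theorems \ref{thm:unique} and \ref{thm:class} are proved in Section \ref{sec:proof}. We first remove $K$ and the first order term by a change of variables. This step and the positivity of the resulting energy are familiar from the study of positive solutions \cite{KL,KT,BO,SW}. We then pass to action--angle variables and take the angle $\theta$ as time, as is done in KAM theory for superquadratic oscillators \cite{DZ,Levi}. All bound states with $k$ nodes become trajectories $(t(\theta),h(\theta))$ of one Hamiltonian system on one interval, where $t=\log r$ and $h$ is a Pohozaev type energy. The new observation is that the Hamiltonian is \emph{convex in $t$ and concave in $h$}. For such systems the product $(t_1-t_2)(h_2-h_1)$ is monotone along any two trajectories, a principle which we take from Rockafellar \cite{Rock}. The boundary conditions force the product to vanish, and uniqueness follows.

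We end this section with some examples and remarks.

\begin{example}
In each of the following cases, with $\Omega=\R^N$, Eq. (\ref{eq}) has exactly one pair of bound states with $k$ nodes for every $k\geq0$, and no other bound state.
\begin{enumerate}
\item The harmonic oscillator: $V=\omega+r^2$, $\omega\geq0$, $K=1$, $2<q<2^*$.
\item The singular and decaying potential $V=Ar^{-\alpha}$, $A>0$, $K=1$, with $\alpha>0$, $\alpha\neq2$ and $q$ strictly between $2^*$ and $q(-\alpha,0)$.
\item The inhomogeneous equation: $V=1+Ar^{-2}$, $A\geq0$, $K=r^b$, $b>-2$, and
$\max\{2,2+\frac{2b}{N-1}\}<q<\frac{2(N+b)}{N-2}$. Here (\ref{brange}) is automatic. When both the inverse square term and the weight are present, the question of uniqueness is raised in \cite{MS} already for positive radial solutions.
\end{enumerate}
\end{example}

\begin{remark}\quad
\begin{enumerate}
\item Theorem \ref{thm:unique} comes from a one-dimensional statement, Lemma \ref{lem:unique}, which has other applications. For planar vortices $u(r)e^{im\vartheta}\in H^1(\R^2)$, $m\neq0$, of $-\Delta u+u=|u|^{q-2}u$, it applies with $\kappa=\frac2{q+2}$, $\xi=r^{-2\kappa}$ and $W=r^{-4\kappa}(r^2+m^2-\kappa^2)$. Hence the real profile $u$ is determined up to sign by its number of nodes.
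\item Our results concern radial solutions and radial perturbations only. They do not cover weights $r^b$ outside (\ref{brange}), the plane without vorticity, or the nonlinearities of type $\min\{u^{q_1-1},u^{q_2-1}\}$ studied in \cite{GR}.
\end{enumerate}
\end{remark}

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:class}}\label{sec:proof}

Set
\[
t=\log r,\qquad T=(t_-,t_+)=(\log r_-,\log r_+),\qquad u=\varphi w,\qquad \xi=r^{N-2}\varphi^2,\qquad ds=\frac{dt}{\xi}.
\]
We regard $\xi$ and $W$ as functions of $t$, and a dot denotes $d/ds=r^{N-1}\varphi^2\,d/dr$. Since $\operatorname{div}(\varphi^2\nabla w)=\varphi\Delta u-u\Delta\varphi$ and $r^{2N-2}K\varphi^{q+2}=1$, Eq. (\ref{eq}) becomes the case $P\equiv0$ of
\begin{equation}\label{normal}
\ddot w+|w|^{q-2}w=W(t)w+P(t)|w|^{p-2}w .
\end{equation}
The last term is included for use in Section \ref{sec:double}. There $p>q$ and $P$ is smooth, positive and log-convex. The only consequences of $(\mathbf K)$ and $(\mathbf V)$ needed for uniqueness are:
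\begin{equation}\label{standing}
\text{$\xi$ and $W$ are smooth, positive and log-convex on $\R$, and $\xi'/\xi$ is bounded.}
\end{equation}
The dilation invariant case is the one in which $T=\R$ and both $\xi$ and $W$ are constant.

The function $v:=\sqrt\xi\,w=r^{(N-2)/2}u$ satisfies $\int_\Omega|\nabla u|^2dx=|\mathbb S^{N-1}|\int_T(v_t^2+\frac{(N-2)^2}4v^2)\,dt$. It follows that every element of $\HV$ is the limit of its products with cut-off functions compactly supported in $(r_-,r_+)$. Moreover, a bound state gives a nonzero solution $w$ of (\ref{normal}) with $P\equiv0$ such that
\begin{equation}\label{adm}
v=\sqrt\xi\,w\in H^1_0(T),\qquad\int_T|w|^q\,\frac{dt}\xi<\infty .
\end{equation}
We call such solutions \emph{admissible}.

Define the energies
\[
J:=\frac12\dot w^2+\frac1q|w|^q-\frac12Ww^2-\frac1pP|w|^p,\qquad h:=\frac J\xi .
\]
Let $\sigma:=\frac{2q}{q+2}>1$, and let $S$ be the periodic solution of $S''+|S|^{q-2}S=0$ with $S(0)=0$, $S'(0)>0$ and $\frac12S'^2+\frac1q|S|^q=\frac1\sigma$. Its zeros are the multiples of a number $\pi_q>0$. The formulas
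\[
w=I^{\frac2{q+2}}S(\theta),\qquad \dot w=I^{\frac q{q+2}}S'(\theta)
\]
define a $C^2$ diffeomorphism $(\theta,I)\mapsto(w,\dot w)$ of $(\R/2\pi_q\mathbb Z)\times(0,\infty)$ onto $\R^2\setminus\{0\}$. Its Jacobian is $\frac q{q+2}S'^2-\frac2{q+2}SS''=1$, so it preserves Hamilton's equations. In these variables
\begin{equation}\label{J}
J=\frac1\sigma I^\sigma-\frac12W(t)S(\theta)^2I^{\frac4{q+2}}-\frac1pP(t)|S(\theta)|^pI^{\frac{2p}{q+2}},
\end{equation}
and along every nonzero solution
\begin{equation}\label{thetadot}
\frac{dJ}{dt}=J_t,\qquad\dot\theta=J_I=\frac{2R}{(q+2)I},\qquad\text{where }R:=\frac q2\dot w^2-w\ddot w .
\end{equation}
Near a point where $J_I>0$, the relation $J(t,I,\theta)=h\,\xi(t)$ defines a function $I=\cI(t,h,\theta)$, with $\cI_h=\xi/J_I$ and $\cI_t=(h\xi'-J_t)/J_I$. Taking $\theta$ as the independent variable, we get from (\ref{thetadot})
\begin{equation}\label{ham}
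\frac{dt}{d\theta}=\cI_h(t,h,\theta),\qquad\frac{dh}{d\theta}=-\cI_t(t,h,\theta).
\end{equation}

\begin{lemma}\label{lem:convex}
\emph{(i)} At every point where $h\geq0$ and $J_I>0$ one has $\cI_{tt}\geq0$. Equality implies $\cI_t=h\xi'=SW'=SP'=0$.

\emph{(ii)} If $P\equiv0$ and $S(\theta)\neq0$, then for all $t\in\R$ and $h\geq0$ the equation $J=h\xi$ has a unique solution $\cI(t,h,\theta)>0$. It satisfies $J_I>0$ and is strictly concave in $h$.
\end{lemma}

\begin{proof}
(i) Fix $h$ and $\theta$, and put $\ell(t)=\log\cI$. Dividing $J=h\xi$ by $I^\sigma$ gives
\[
\frac1\sigma=h\xi\,I^{-\sigma}+\frac12WS^2I^{\frac4{q+2}-\sigma}+\frac1pP|S|^pI^{\frac{2p}{q+2}-\sigma}.
\]
Each nonzero term on the right has the form $m_i=\exp(\psi_i(t)-\beta_i\ell(t))$, where $\psi_i$ is, up to a constant, one of the convex functions $\log\xi$, $\log W$, $\log P$. Moreover $\sum\beta_im_i=I^{1-\sigma}J_I>0$. Differentiating twice in $t$, we find
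\[
\ell''\sum\beta_im_i=\sum m_i\big(\psi_i''+(\psi_i'-\beta_i\ell')^2\big)\geq0 .
\]
Hence $\cI_{tt}=\cI(\ell''+\ell'^2)\geq0$. Equality forces $\ell'=0$ and $\psi_i'=0$ for each nonzero term.

(ii) Since $\frac4{q+2}<1<\sigma$, the function $I\mapsto J$ is strictly convex. It vanishes at $0$, is negative for small $I>0$, and tends to $+\infty$. So it has positive derivative where $I>0$ and $J\geq0$, and its inverse there is strictly concave.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $w$ be admissible, positive near $t_-$, with exactly $k$ zeros. Then $J\geq0$ and $R>0$ on $T$, the function $w$ tends to $0$ at both ends, and a suitable determination of $\theta$ increases from $0$ to $(k+1)\pi_q$. If $t_+=\infty$, then
\begin{equation}\label{tail}
t\leq C\log\frac1{|S(\theta)|}\ \text{ for large }t,\qquad\liminf_{t\to\infty}\,h\log\frac1{|S(\theta)|}=0 .
\end{equation}
\end{lemma}

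\begin{proof}
Conditions (\ref{standing}) and (\ref{adm}) are invariant under $t\mapsto-t$, so the two ends can be treated alike.

\emph{Step 1: $\liminf|w|=0$ at each end.} By (\ref{adm}), $v\to0$ at both ends, which settles the case of a finite end. If $|w|\geq c>0$ near an infinite end, then $\xi\to0$ there and the integral in (\ref{adm}) diverges.

\emph{Step 2: $J\geq0$.} Fix $t_0\in T$. By symmetry we may assume $W'(t_0)\geq0$, and then $W'\geq0$ on $[t_0,t_+)$ by convexity. On this interval
\[
\frac d{dt}\,\frac JW=-\frac{W'}{W^2}\Big(\frac12\dot w^2+\frac1q|w|^q\Big)\leq0 .
\]
Since $J/W\geq-w^2/2$, Step 1 gives $J(t_0)\geq0$.

\emph{Step 3: the range of $\theta$.} From (\ref{J}) and $J\geq0$ we get $\frac{q-2}qI^{\sigma-1}\leq\dot\theta\leq I^{\sigma-1}$. In particular $R>0$. As $\dot w/w=I^{\sigma-1}S'/S$, we obtain
\begin{equation}\label{logw}
\frac{d}{d\theta}\log|w|=\mu(\theta)\frac{S'(\theta)}{S(\theta)},\qquad1\leq\mu(\theta)\leq\frac q{q-2}.
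\end{equation}
Choose $\theta\in(0,\pi_q)$ near $t_-$. The zeros of $w$ then occur at $\pi_q,\dots,k\pi_q$. If $\theta$ had a limit smaller than $(k+1)\pi_q$ at $t_+$, then (\ref{logw}) would keep $\log|w|$ bounded there, against Step 1. In the same way $\theta\to0$ at $t_-$. It also follows from (\ref{logw}) that, near each end, $|w|$ tends monotonically to $0$ and $\log(1/|w|)$ is comparable to $\log(1/|S(\theta)|)$.

From now on $t_+=\infty$ and, changing sign if necessary, $w>0$ for large $t$. It suffices to prove (\ref{tail}) with $w$ in place of $|S(\theta)|$.

\emph{Step 4: $w$ decays exponentially in $t$.} If $\xi'>0$ somewhere, then $\xi$ grows exponentially, and the claim follows because $v$ is bounded. Otherwise $\xi$ is nonincreasing, so $s\geq ct$ for large $t$. In this case $W$ is bounded away from zero near $+\infty$. If not, convexity gives $W'<0$ everywhere, so $J$ is strictly increasing and eventually exceeds a positive constant. Then so does $\dot w^2$, which is impossible since $w\to0$ as $s\to\infty$. Now $J\geq0$ yields $\dot w^2\geq(W-\frac2qw^{q-2})w^2\geq c^2w^2$ for large $s$, whence $w\leq Ce^{-cs}$. This proves the first part of (\ref{tail}).

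\emph{Step 5: the second part of (\ref{tail}).} For large $t$, $|S'(\theta)|$ is bounded away from zero. Hence $J\leq I^\sigma/\sigma\leq C\dot w^2$, that is, $h\leq C\xi w_t^2$. Since $v\in L^2$, there are $\tau_n\to\infty$ with $\tau_nv(\tau_n)^2\to0$. The mean value theorem, applied to the decreasing function $\sqrt w$, gives a point of $[\tau_n,\tau_n+1]$ at which $w_t^2\leq4w(\tau_n)w$. Recall that $\xi'/\xi$ is bounded and that $x\log(1/x)$ increases for small $x$. At that point we therefore have
\[
h\log\frac1w\leq C\xi(\tau_n)w(\tau_n)^2\log\frac1{w(\tau_n)}\leq Cv(\tau_n)^2\Big(\tau_n+\log\frac1{v(\tau_n)}\Big)\to0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:unique}
Assume (\ref{standing}). If two different admissible solutions are positive near $t_-$ and have the same finite number of zeros, then $T=\R$ and $\xi,W$ are constant.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ends}, the two solutions give trajectories $(t_1,h_1)$ and $(t_2,h_2)$ of (\ref{ham}) on the same interval $0<\theta<(k+1)\pi_q$, with $h_1,h_2\geq0$. Put
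\[
\Phi(\theta):=(t_1-t_2)(h_2-h_1).
\]
Fix $\theta\notin\pi_q\mathbb Z$, and let a superscript $ij$ denote evaluation at $(t_i,h_j,\theta)$. By Lemma \ref{lem:convex},
\begin{equation}\label{four}
\begin{aligned}
\cI_h^{11}(h_2-h_1)&\geq\cI^{12}-\cI^{11},&\qquad\cI_h^{22}(h_1-h_2)&\geq\cI^{21}-\cI^{22},\\
\cI_t^{11}(t_1-t_2)&\geq\cI^{11}-\cI^{21},&\cI_t^{22}(t_2-t_1)&\geq\cI^{22}-\cI^{12}.
\end{aligned}
\end{equation}
The left sides add up to $\Phi'(\theta)$, by (\ref{ham}), and the right sides add up to $0$. So $\Phi$ is nondecreasing.

Suppose that $\Phi(\theta_0)>0$. After exchanging the indices if necessary, $t_1>t_2$ and $h_2>h_1\geq0$ for all $\theta\geq\theta_0$. Thus
\[
0<\Phi(\theta_0)\leq(t_1-t_2)\,h_2\qquad\text{for all }\theta\geq\theta_0 .
\]
Let $\theta\to(k+1)\pi_q$. If $t_+<\infty$, then $t_1-t_2\to0$ while $h_2$ stays bounded. If $t_+=\infty$, the right side has lower limit $0$ by (\ref{tail}). Both cases are contradictory, so $\Phi\leq0$. The reflection $w(t)\mapsto(-1)^kw(-t)$ replaces $(\theta,t,h)$ by $((k+1)\pi_q-\theta,-t,h)$ and changes the sign of $\Phi$. Hence $\Phi\equiv0$.

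All the inequalities (\ref{four}) are therefore equalities. By strict concavity, $h_1=h_2$. Then $t_1\neq t_2$ for every $\theta\notin\pi_q\mathbb Z$, since otherwise the two solutions would have the same Cauchy data. So $\cI(\cdot,h_1,\theta)$ is affine between $t_1$ and $t_2$, and Lemma \ref{lem:convex}(i) gives $\cI_t=W'=0$ there. As $t_1(\theta)$ runs over $T$, the function $W$ is constant on $T$. Also, the two solutions have the same action $I$ at each $\theta$.

By (\ref{thetadot}) they have the same $\dot\theta$ at each $\theta$, so $s(t_1(\theta))-s(t_2(\theta))$ is a nonzero constant. The interval $s(T)$ is then invariant under a translation and must be $\R$. This means that $\int dt/\xi$ diverges at both ends of $T$. Hence $T=\R$ and the log-convex function $\xi$ is constant.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:unique}}]
Given two bound states with $k$ nodes, choose their signs so that both are positive near $r_-$, and apply Lemma \ref{lem:unique}.
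\end{proof}

For Theorem \ref{thm:class} we need the infinitesimal version of this argument. It does not use concavity in $h$, so we allow $P\not\equiv0$. Let $w$ solve (\ref{normal}) on $T$ with $J\geq0$ and $R>0$. Along $w$, define
\[
z:=\frac2{q+2}\,\frac{\cI_t}{\cI},\qquad\phi_1:=zw-\frac{\dot w}\xi,\qquad\phi_2:=\frac q2z\dot w-\frac{\ddot w}\xi,\qquad\Lambda:=\cI_{tt}\,\dot\theta\geq0 .
\]
The linearization of (\ref{normal}) is $\ddot\psi+\mathcal P\psi=0$, where $\mathcal P:=(q-1)|w|^{q-2}-W-(p-1)P|w|^{p-2}$. If $u=\varphi w$ and $\psi$ has compact support in $T$, an integration by parts gives
\begin{equation}\label{Q}
Q_u(\varphi\psi)=|\mathbb S^{N-1}|\int(\dot\psi^2-\mathcal P\psi^2)\,ds .
\end{equation}

\begin{lemma}\label{lem:index}
Let $w$ be as above, with exactly $k$ zeros. Assume that $Q_u$ is continuous on $\HV$ and negative definite on a subspace $E_-$ of dimension $k+1$. Then $u$ has Morse index $k+1$. If $\varphi\psi\neq0$ belongs to the kernel of $Q_u$, then $\Lambda\equiv0$ and $\phi_1\dot\psi\equiv\phi_2\psi$.
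\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{riccati}
\phi_1(\dot\phi_2+\mathcal P\phi_1)-\phi_2(\dot\phi_1-\phi_2)=-\Lambda .
\end{equation}
Fix a point $(t_0,h_0,\theta_0)$ of the trajectory, and let $w_\varepsilon$ be the local solution for which $(t,h)=(t_0+\varepsilon,h_0)$ at $\theta=\theta_0$. Let $X,Y$ be the derivatives of $t,h$ with respect to $\varepsilon$ at fixed $\theta$, and let $\chi$ be the derivative of $w_\varepsilon$ at fixed $s$, all at $\varepsilon=0$. Differentiating the formulas that express $(w,\dot w)$ in terms of $\theta$ and $I=\cI(t,h,\theta)$, we get
\[
(\chi,\dot\chi)=Xe_1+Ye_2,\qquad e_1:=(\phi_1,\phi_2),\quad e_2:=\frac\xi R\Big(w,\frac q2\dot w\Big).
\]
The definitions of $\phi_1,\phi_2$ and $R$ give $\det(e_1,e_2)=-1$. The vector $(\chi,\dot\chi)$ solves $\dot x=Mx$, where $M(x_1,x_2):=(x_2,-\mathcal Px_1)$. At the chosen point we have $X=1$, $Y=0$ and, by (\ref{ham}), $\dot Y=-\Lambda$. So $\dot e_1-Me_1=-\dot Xe_1+\Lambda e_2$ there. Taking the determinant with $e_1$ proves (\ref{riccati}).

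Let $Z$ be the zero set of $\phi_1$. On $Z$, the identity $\det(e_1,e_2)=-1$ gives $w\phi_2>0$, and (\ref{riccati}) gives $\phi_2\dot\phi_1\geq\phi_2^2$. Hence $w\dot\phi_1>0$ on $Z$. So $Z$ contains no zero of $w$ and at most one point of each nodal interval, that is, at most $k+1$ points in all.

Outside $Z$, the quotient $\beta:=\phi_2/\phi_1$ satisfies $\dot\beta+\beta^2+\mathcal P=-\Lambda/\phi_1^2$, and therefore
\[
\dot\psi^2-\mathcal P\psi^2=(\dot\psi-\beta\psi)^2+\frac{\Lambda\psi^2}{\phi_1^2}+\frac d{ds}(\beta\psi^2).
\]
If $\psi\in H^1_{\rm loc}$ vanishes on $Z$, then $\beta\psi^2\to0$ at the points of $Z$, since the zeros of $\phi_1$ are simple. Let $H_Z$ be the subspace of the functions in $\HV$ that vanish on $Z$. By (\ref{Q}), cut-off functions and Fatou's lemma,
\begin{equation}\label{picone}
Q_u(\varphi\psi)\geq|\mathbb S^{N-1}|\int\Big((\dot\psi-\beta\psi)^2+\frac{\Lambda\psi^2}{\phi_1^2}\Big)ds\geq0\qquad\text{for all }\varphi\psi\in H_Z .
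\end{equation}
As $H_Z$ has codimension at most $k+1$, we get $\HV=E_-\oplus H_Z$, and the Morse index is $k+1$.

Finally, let $\eta=\varphi\psi\neq0$ be in the kernel, and split it as $\eta=\eta_-+\eta_Z$. Then $0\leq Q_u(\eta_Z)=Q_u(\eta_-)$, so $\eta_-=0$. Thus $\eta\in H_Z$ and the integral in (\ref{picone}) vanishes. Since $\psi$ solves the linearized equation, its zeros are isolated, and the last assertion follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:class}}]
Let $u$ be a bound state, and let $\eta_i$ be its restrictions to the nodal intervals, extended by zero. Testing the equation gives $\|\eta_i\|^2=\int K|\eta_i|^qdx\leq C\|\eta_i\|^q$. So the norms $\|\eta_i\|$ are bounded away from zero, and $u$ has a finite number $k$ of nodes. The form $Q_u$ is continuous by H\"older's inequality, and $Q_u(\eta_i)=-(q-2)\|\eta_i\|^2$. By Lemmas \ref{lem:ends} and \ref{lem:index}, with $E_-$ spanned by the $\eta_i$, the Morse index is $k+1$.

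Suppose that $\varphi\psi\neq0$ is in the kernel. By Lemmas \ref{lem:index} and \ref{lem:convex}(i), we have $W'=z=h\xi'=0$ and $\dot w\dot\psi=\ddot w\psi$ on $T$. At a finite end of $T$ we would have $\psi=0$ and $\dot w\neq0$, hence $\dot\psi=0$ and $\psi\equiv0$. So $T=\R$, and both $W$ and $J$ are constant. If $J>0$, then $\xi'\equiv0$. If $J=0$, then $|\dot w|\leq\sqrt W|w|$, so $w$ can tend to $0$ only as $|s|\to\infty$. Then $s(T)=\R$ and again $\xi$ is constant. In both cases the equation is dilation invariant, which was excluded.

Assume now that the embedding is compact. Consider $\mathcal E(u):=-\log\int K|u|^qdx$ on the projective space $\mathbb P:=\{\|u\|=1\}/\{\pm1\}$. This function is $C^2$ and bounded from below, and compactness gives the Palais--Smale condition. Its critical points are the normalized pairs $\pm u$ of bound states. The Hessian at such a point is the restriction of $qQ_u$ to $u^\perp$. Since $u^\perp$ is $Q_u$-orthogonal to $u$ and $Q_u(u)<0$, the critical point is nondegenerate and its index is the number of nodes of $u$.

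For each $k\geq0$ we have $H_k(\mathbb P;\mathbb Z_2)\neq0$, so some sublevel set of $\mathcal E$ has nonzero $k$-th homology. By the Morse inequalities \cite[Chapter I]{Chang}, it contains a critical point of index $k$. Thus a bound state with $k$ nodes exists, and it is unique up to sign by Theorem \ref{thm:unique}.
\end{proof}

\section{Uniqueness for a double power nonlinearity}\label{sec:double}

In this section $\Omega=\R^N$, $V=\omega>0$, $K=1$ and $f(u)=|u|^{q-2}u-|u|^{p-2}u$. We set $g(u):=f(u)-\omega u$ and $G(u):=\int_0^ug$, and a bound state is now a nonzero solution of
\begin{equation}\label{ode}
u''+\frac{N-1}ru'+g(u)=0,\qquad u'(0)=0,
\end{equation}
that tends to $0$ at infinity. It is standard that $u$ and $u'$ then decay exponentially, and that $G$ must be positive somewhere. The positive bound state is known to be unique and nondegenerate \cite{ST,LRN}. We extend this to all the excited states.

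\begin{theorem}\label{thm:double}
Let $N\geq3$, $2<q\leq2^*$, $p>q$, and let $\omega>0$ be such that $G$ is positive somewhere. For every $k\geq0$ there is exactly one bound state $u_k$ with $k$ nodes and $u_k(0)>0$. It is nondegenerate and has Morse index $k+1$. Moreover $u_0(0)<u_1(0)<u_2(0)<\cdots$.
\end{theorem}

The Hamiltonian $\cI$ need no longer be concave in $h$, so we replace Lemma \ref{lem:unique} by Lemma \ref{lem:index} and a classical shooting scheme (cf. \cite{Kwong,Tang}).

The function $g$ has two positive zeros $\gamma_1<\gamma_2$. On $(0,\infty)$ it is positive exactly between them, and $G(\gamma_1)<0<G(\gamma_2)$. Let $u(\cdot\,;a)$ solve (\ref{ode}) with $u(0)=a$, and let $n(a)\leq\infty$ be its number of zeros. For $a\geq\gamma_2$ the solution is nondecreasing, so we only consider $0<a<\gamma_2$. The energy $E:=\frac12u'^2+G(u)$ satisfies $E'=-\frac{N-1}ru'^2$. Hence $|u|<\gamma_2$, and $u$ has no zero once $E$ is negative.

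If $E$ is never negative, as is the case for a bound state, then $E>0$. At each critical point we then have $G(u)>0$, so $ug(u)>0$ and $|u|$ has a strict local maximum. In particular, a bound state with $k$ nodes has exactly one critical point in each nodal interval. We denote these points by $0=\rho_0<\dots<\rho_k$.

We use the variables of Section \ref{sec:proof}. Put
\[
\nu:=\frac{N-2}2,\qquad\kappa:=\frac{2N-2}{q+2},\qquad\lambda:=\kappa-\nu,\qquad c:=\nu^2-\lambda^2=\kappa^2-2\kappa\lambda .
\]
Since $2<q\leq2^*$ and $N\geq3$, we have $0\leq\lambda<\nu$ and $c>0$. Also $(q-2)\kappa=2-4\lambda$. By (\ref{Wpower}), $w=r^\kappa u$ solves (\ref{normal}) with
\[
\xi=r^{-2\lambda},\qquad W=\xi^2(c+\omega r^2),\qquad P=r^{-(p-q)\kappa},
\]
all of which are log-convex in $t$.

\begin{lemma}\label{lem:positive}
Along every bound state, $J>0$ and $R>0$ for all $r>0$.
\end{lemma}

\begin{proof}
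This is clear at the nodes. Elsewhere set
\[
B:=\xi^2w^2=r^{2(\nu-\lambda)}u^2,\qquad y:=\frac{w_t}w=\kappa+\frac{ru'}u,\qquad m(u):=\frac{qG-ug}{u^2}=\frac{p-q}p|u|^{p-2}-\frac{q-2}2\omega .
\]
The definitions of $J$ and $R$ give
\begin{align}
J&=\frac B2\Big(y^2-c+\frac{2r^2G}{u^2}\Big)=B\Big(\kappa\lambda+\kappa\frac{ru'}u+\frac{r^2E}{u^2}\Big),\label{a}\\
R&=B\Big(\frac q2y^2-c+\frac{r^2g}u\Big)=qJ+B\Big(\frac{q-2}2c-r^2m\Big),\label{b}\\
R&=B\Big(-\frac{dy}{dt}+\frac y2\big(4\lambda+(q-2)y\big)\Big).\label{c}
\end{align}
From $dJ/dt=J_t$ and the last expression in (\ref{b}) we also get
\begin{equation}\label{d}
\frac{dJ}{dt}=Br^2\Big(\frac{2\lambda c}{r^2}+\kappa m\Big),\qquad
\frac{dR}{dt}=B\Big(c\big(4\lambda+(q-2)y\big)-\frac{r^3u'}u\big(2m+um'(u)\big)\Big).
\end{equation}

\emph{Positivity of $J$.} Where $uu'\geq0$, it follows from (\ref{a}). Consider a maximal interval on which $|u|$ decreases. There $2\lambda cr^{-2}+\kappa m(u)$ is strictly decreasing. By (\ref{d}), $J$ is either strictly monotone, or strictly increasing and then strictly decreasing. Its limits at the ends of the interval are nonnegative: they are positive at a node and at $\rho_i>0$, and they vanish at $0$ and $\infty$. So $J>0$ in the interval.

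\emph{Positivity of $R$.} Where $m(u)\leq0$, it follows from (\ref{b}). Next, $(G/u^q)'=-mu^{1-q}$ for $u>0$. So $G/u^q$ attains its positive maximum at the positive zero of $m$, where $ug=qG>0$. That zero therefore exceeds $\gamma_1$, and along the solution
\begin{equation}\label{large}
m(u)>0\quad\Longrightarrow\quad0<ug(u)<qG(u).
\end{equation}
If $m(u)>0$ and $uu'\geq0$, then $y^2\geq\kappa^2\geq c$, and the first expression in (\ref{b}) is positive.

It remains to treat an interval $(\rho_i,\bar\rho)$ on which $|u|$ decreases and $m(u)>0$. We claim that $y$ is strictly decreasing there. Set $\Psi:=r^NE+\nu r^{N-1}uu'$ and
\[
D:=-r^{N-2}u^2\,\frac{dy}{dt}=2\Psi+r^N(ug-2G).
\]
By (\ref{ode}),
\[
\frac{d\Psi}{dt}=r^N(NG-\nu ug),\qquad\frac{dD}{dt}=r^N\Big(2ug+\frac{ru'}u\,(u^2g'-ug)\Big).
\]
We have $\Psi(\rho_i)\geq0$, and $d\Psi/dt>0$ by (\ref{large}) and $\nu q\leq N$. So $D>0$ at the points of $(\rho_i,\bar\rho)$ where $ug\geq2G$. The other points are those where $\frac{q-2}q|u|^q<\frac{p-2}p|u|^p$, and they form an initial segment of the interval. On this segment $u^2g'-ug=(q-2)|u|^q-(p-2)|u|^p<0$, so $D$ increases strictly from $D(\rho_i)\geq0$. This proves the claim.

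Thus $y$ decreases from the value $\kappa>0$. By (\ref{c}), $R>0$ while $y\geq0$. By (\ref{d}), $R$ increases while $-\frac{4\lambda}{q-2}\leq y\leq0$. Afterwards $R>0$ by (\ref{c}) again.
\end{proof}

\begin{lemma}\label{lem:shoot}
Let $u=u(\cdot\,;a)$ be a bound state with $k$ nodes. Then $u$ is nondegenerate and has Morse index $k+1$. For $\tilde a$ close to $a$, one has $n(\tilde a)=k$ if $\tilde a<a$ and $n(\tilde a)=k+1$ if $\tilde a>a$.
\end{lemma}

\begin{proof}
Let $\eta_i$ be the restriction of $u'$ to $(\rho_i,\rho_{i+1})$, extended by zero, where $0\leq i\leq k$ and $\rho_{k+1}:=\infty$. Differentiating (\ref{ode}) gives $Q_u(\eta_i)=-(N-1)\int\eta_i^2|x|^{-2}dx<0$. By Lemma \ref{lem:positive} we may apply Lemma \ref{lem:index}. Since $P'\neq0$, Lemma \ref{lem:convex}(i) gives $\Lambda\not\equiv0$. This proves the first assertion.

By Sturm's oscillation theorem, the regular solution $\phi:=\partial u/\partial a$ of the linearized equation has exactly $k+1$ zeros. So $u\phi<0$ for large $r$. For large $r$ we also have $g'(u)<-\omega/2$, and $r^{N-1}|\phi|'$ is increasing. If it stayed negative, then $\phi$ would decay exponentially, against nondegeneracy. Hence $\phi\phi'>0$ for large $r$.

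Suppose that $u>0$ near infinity; the other case is symmetric. Fix $\delta\in(0,\gamma_1)$ with $g'<0$ on $[-\delta,\delta]$. Then fix $r_0$ such that $0<u<\delta$ and $u'<0$ on $[r_0,\infty)$, and $\phi(r_0),\phi'(r_0)<0$. For $\tilde a$ close to $a$, the solution $\tilde u=u(\cdot\,;\tilde a)$ has exactly $k$ zeros in $[0,r_0]$, with $0<\tilde u(r_0)<\delta$ and $\tilde u'(r_0)<0$. At $r_0$, the difference $d:=\tilde u-u$ and its derivative have the sign of $a-\tilde a$. As long as $|\tilde u|\leq\delta$, the function $(r^{N-1}d')'$ has the sign of $d$, so $|d|$ increases.

Let $\tilde a<a$. Then $\tilde u\geq d(r_0)>0$ as long as $\tilde u$ decreases. If it stops decreasing, its energy at that point is $G(\tilde u)<0$. In either case $n(\tilde a)=k$.

Let $\tilde a>a$. Then $\tilde u\leq u+d(r_0)$ as long as $\tilde u\geq0$. So $\tilde u$ has a first zero $\zeta>r_0$, and $\zeta\to\infty$ as $\tilde a\to a$. On $[r_0,\zeta]$ the function $\tilde u$ is decreasing and, by (\ref{ode}), convex. Hence $|\tilde u'(\zeta)|\leq\tilde u(\zeta-1)\leq u(\zeta-1)$, and its energy satisfies $\zeta\tilde E(\zeta)\to0$. A further zero would require $|\tilde u|$ to climb from $0$ to $\delta$ with $\tilde E>0$. But while $|\tilde u|\leq\delta$,
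\[
(r\tilde E)'=G(\tilde u)-\Big(N-\frac32\Big)\tilde u'^2\leq-2\sqrt{|G(\tilde u)|}\,|\tilde u'| ,
\]
so $r\tilde E$ would drop by at least $2\int_0^\delta\sqrt{|G|}$. This is impossible for $\tilde a$ close to $a$, and $n(\tilde a)=k+1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:double}}]
Since zeros are simple, the sets $\mathcal O_k:=\{a\in(0,\gamma_2):n(a)\geq k+1\}$ are open. We claim that every boundary point $a\in(0,\gamma_2)$ of $\mathcal O_k$ is the initial value of a bound state with $k$ nodes.

Indeed $n(a)\leq k$. If $E$ were negative somewhere, $n$ would be constant near $a$. So $E>0$, and after its last zero the solution has at most one critical point. It therefore converges to a zero of $g$ at which $0\leq G<G(\gamma_2)$, that is, to $0$. So it is a bound state, and Lemma \ref{lem:shoot} gives $n(a)+1\geq k+1$. This proves the claim.

Suppose that $a<a'$ are both initial values of bound states with $k$ nodes. By Lemma \ref{lem:shoot}, the set $\mathcal O_k\cap(a,a')$ is nonempty and its supremum $\bar a$ is smaller than $a'$. By the claim, $\bar a$ gives a bound state with $k$ nodes. By Lemma \ref{lem:shoot} again, a left neighbourhood of $\bar a$ is disjoint from $\mathcal O_k$, a contradiction. This proves uniqueness.

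By \cite{BL}, for $N\geq3$ there are infinitely many radial bound states whenever $g$ is odd and $C^1$, $g'(0)<0$, $\limsup_{u\to\infty}g(u)/u^{2^*-1}\leq0$ and $G$ is positive somewhere. Each has finitely many nodes, because $|u|$ exceeds $\gamma_1$ between two nodes. By uniqueness their numbers of nodes are unbounded, so every $\mathcal O_k$ is nonempty. Since $n=0$ on $(0,\gamma_1]$, the number $\inf\mathcal O_k$ is a boundary point of $\mathcal O_k$ in $(0,\gamma_2)$. It is the initial value of $u_k$, and these values increase with $k$ because $\mathcal O_{k+1}\subseteq\mathcal O_k$. The remaining assertions are contained in Lemma \ref{lem:shoot}.
\end{proof}

\end{document}
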